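\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cC}{\mathcal C}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{noTitle}[equation]{}

\begin{document}

\title[The hard Lefschetz property in complexity one and two]{The Hard Lefschetz Property\\ in Complexity One and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Toric symplectic manifolds are K\"ahler, so they satisfy the hard Lefschetz theorem. An action of a smaller torus need not preserve any K\"ahler structure. Karshon asked whether hard Lefschetz still holds when the fixed points are isolated. We answer yes, in every dimension, for actions of complexity at most two. In complexity one we need no hypothesis on the fixed points. The proof assembles the Hodge--Riemann relations from pieces of dimension at most four. We also answer yes for circle actions with an index-increasing momentum map, and for those that deform equivariantly to K\"ahler actions.
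\end{abstract}

\maketitle

\section{Introduction}

Let a torus $T$ act effectively on a closed connected symplectic manifold $(M^{2n},\omega)$, with momentum map $\Phi\colon M\to\mathfrak t^*$. We call $M$ a {\bf Hamiltonian $T$-space} of {\bf complexity} $n-\dim T$. It has the {\bf hard Lefschetz property} if
$$[\omega]^{n-j}\colon H^j(M;\R)\to H^{2n-j}(M;\R)$$
is an isomorphism for all $j\le n$. We say that it is {\bf Hodge--Riemann} if, whenever $2k\le n$,
\begin{equation}\label{eq:HR}
(-1)^k\int_M\alpha^2\,\omega^{n-2k}>0\quad\text{for all nonzero }\alpha\in H^{2k}(M;\R)\text{ with }[\omega]^{n-2k+1}\alpha=0 .
\end{equation}
These are the relations satisfied by a K\"ahler manifold whose even cohomology has type $(k,k)$. They imply hard Lefschetz in even degrees.

Spaces of complexity zero are K\"ahler by a theorem of Delzant \cite{De}, and so are four-dimensional Hamiltonian $S^1$-spaces by a theorem of Karshon \cite{Ka}. On the other hand, Tolman \cite{To} found a six-dimensional complexity one space, with isolated fixed points, that has no invariant K\"ahler structure. In 2005 Karshon asked whether a Hamiltonian circle action with isolated fixed points nevertheless forces the hard Lefschetz property. Tolman asked whether it at least forces the even Betti numbers to be unimodal \cite[Problems 4.2 and 4.3]{BIRS}.

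Karshon's question has a positive answer for semifree actions \cite{ChoSemi}, for momentum maps that are constant on the fixed points of each index \cite{CKself}, and for six-dimensional GKM spaces \cite{CKgkm}. Tolman's question has a positive answer in dimensions eight \cite{CK8} and ten \cite{Cho10}, and for index-increasing momentum maps \cite{ChoInd}.

Our first main result settles both questions in complexity one and two.

\begin{Theorem}\label{thm:main}
Let $M$ be a Hamiltonian $T$-space of complexity at most two.
\begin{enumerate}
\item[(A)] Suppose that every four-dimensional component of $M^T$ has $b^+=1$. Then $M$ is Hodge--Riemann. So is the reduced space of $M$ by any subtorus at any regular value.
\item[(B)] If the fixed points are isolated, then $M$ has the hard Lefschetz property, and its even Betti numbers are unimodal.
\item[(C)] If the complexity is one, then $M$ has the hard Lefschetz property, whatever its fixed set.
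\end{enumerate}
\end{Theorem}

The hypothesis in (A) cannot be dropped, and (C) fails in complexity two. Indeed, Cho \cite{ChoK3} has constructed a six-dimensional Hamiltonian $S^1$-space with fixed $K3$ surfaces that violates hard Lefschetz in degree two.

Our strategy resembles that of Holm and Kessler \cite{HK}. They compute the equivariant cohomology of the pieces of dimension at most four of a complexity one space, and then use the Morse theory of $\Phi$ to assemble the whole. Here the object to be assembled is an inequality. We cut $M$ until every piece is a bundle with small toric fibers over an orbifold of lower dimension. Morse theory shows that \eqref{eq:HR} survives when the pieces are glued back together. The induction ends in dimension four, where \eqref{eq:HR} says that $b^+=1$. As in \cite{HK}, the submanifolds fixed by subtori of codimension one play a central part: they control $b^+$ in (A), and the odd cohomology in (C).

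Several ingredients are borrowed. Proving Hodge--Riemann relations by elementary modifications goes back to McMullen \cite{McM}. The linear algebra of the gluing step is a simple case of the theory of Hodge--Lefschetz modules of Saito and Deligne \cite{Sa,GN}. We remove critical levels by the blowups of Kirwan \cite{Ki2} and Meinrenken--Sjamaar \cite{MS}.

Our second main result places no bound on the complexity. A momentum map for a circle action with isolated fixed points is {\bf index-increasing} if $\Phi(p)<\Phi(q)$ whenever the fixed point $p$ has smaller index than the fixed point $q$.

\begin{Theorem}\label{thm:circle}
Let $(M,\omega)$ be a Hamiltonian $S^1$-space with isolated fixed points. Then $M$ is Hodge--Riemann, and so has the hard Lefschetz property, in each of the following cases.
\begin{enumerate}
\item[(A)] The momentum map is index-increasing.
\item[(B)] A path of invariant symplectic forms joins $\omega$ to the K\"ahler form of an invariant K\"ahler structure.
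\end{enumerate}
\end{Theorem}

Part (A) contains the hard Lefschetz theorem of \cite{CKself} and the unimodality theorem of \cite{ChoInd}. Like them, it rests on the signs in the localization formula. Part (B) combines the gluing argument with a convexity property of \eqref{eq:HR}, which we prove in the appendix. We do not settle Karshon's question for arbitrary circle actions in dimension eight or more, nor Tolman's in dimension twelve or more.

\section{Hamiltonian circle actions on orbifolds}\label{se:orb}

Our induction passes through reduced spaces, so we work with closed symplectic orbifolds. The facts in this section are standard; see \cite{Ki,Le} for manifolds and \cite{LT,MS} for Morse theory, normal forms and cuts on orbifolds. Cohomology has real coefficients, so Poincar\'e duality and the Thom, Gysin and Leray--Hirsch theorems apply. Integrals are taken over the underlying space. We write $S^1=\R/\Z$, and pass to a finite cover of the circle when needed to make weights integral. Definition \eqref{eq:HR} applies to orbifolds, one component at a time. The empty set is Hodge--Riemann.

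\begin{noTitle}\label{morse}
{\bf Morse theory.}
Let $S^1$ act on a closed connected symplectic orbifold $X$ with momentum map $\Phi$. Then $\Phi$ is a perfect Morse--Bott function with even indices, and its critical set is the fixed set. There is one minimal and one maximal fixed component, and $H^*(X)$ restricts onto the cohomology of each. The other components are called {\bf interior}; they have weights of both signs.

For a Hamiltonian $T$-space $M$, the module $H^*_T(M)$ is free over $R=H^*(BT)$ and injects into $H^*_T(M^T)$. Its quotient by $R^{>0}H_T^*(M)$ is $H^*(M)$.
\end{noTitle}

\begin{noTitle}\label{cuts}
{\bf Cuts.}
Suppose that a circle acts on an open set $U\subset X$ with momentum map $\psi$, that $\delta$ is a regular value, and that $\{\psi\le\delta\}$ is compact. Put $S=\psi^{-1}(\delta)$. Collapsing the orbits in $S$ turns $X\smallsetminus\{\psi<\delta\}$ and $\{\psi\le\delta\}$ into closed symplectic orbifolds $X_1$ and $X_2$, the {\bf pieces} of the cut. Both contain the {\bf divisor} $D=S/S^1$, and its two normal bundles have opposite Euler classes.

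For a global action and regular values $s<t$, we write $X_t=\Phi^{-1}(t)/S^1$ for the reduced space. Cutting at $s$ and $t$ turns $\Phi^{-1}([s,t])$ into the {\bf slab} $X_{[s,t]}$. We allow $s$ and $t$ to lie outside $\Phi(X)$.
\end{noTitle}

\begin{noTitle}\label{model}
{\bf Blowups.}
Let $F$ be a fixed component at level $c$. Its normal bundle is $Q\times_GV$, where $V=\bigoplus_{w\neq0}V_w$ is a sum of weight spaces, $G=\prod U(V_w)$, and $Q\to F$ is a principal orbibundle. A neighborhood of $F$ is isomorphic to a neighborhood of the zero section, with the minimal coupling form. There
$$\Phi=c+\psi_+-\psi_-,\qquad\text{where}\qquad \psi_\pm=\sum_{\pm w>0}\pi|w|\,|z_w|^2 .$$
The function $\psi_F=\psi_++\psi_-$ generates a second circle action near $F$. The outer piece of the cut along $\psi_F=\delta$ is the {\bf blowup of size $\delta$} along $F$. Its new fixed points lie where $\psi_-$ or $\psi_+$ vanishes, so they are at the levels $c\pm\delta$. At every other point of $\{\psi_F=\delta\}$ the two circles together act locally freely. Hence this cut commutes with reduction and cutting at regular values different from $c\pm\delta$.

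If the circle lies in a torus $T$ that acts on $X$ and fixes $F$, the construction can be made $T$-equivariant. The new components of the $T$-fixed set are then weighted projective bundles over $F$.
\end{noTitle}

\begin{noTitle}\label{toric}
{\bf Toric orbifolds.}
A closed toric symplectic orbifold is K\"ahler \cite{LT}, and all its cohomology has type $(k,k)$. By Hodge theory for orbifolds, or by \cite{McM}, it is Hodge--Riemann.
\end{noTitle}

\section{The Hodge--Riemann relations}\label{se:alg}

Let $A=\bigoplus_{k=0}^dA^k$ be a finite-dimensional real vector space. Let $\langle\,,\rangle$ be a nondegenerate symmetric pairing with $\langle A^i,A^j\rangle=0$ unless $i+j=d$. A self-adjoint operator $L$ of degree one is {\bf Lefschetz} if $L^{d-2k}\colon A^k\to A^{d-k}$ is bijective for all $2k\le d$. It is a {\bf polarization} if, for all $2k\le d$, the form $(-1)^k\langle a,L^{d-2k}a\rangle$ is positive definite on the primitive space $P^k=A^k\cap\ker L^{d-2k+1}$. We then call $A$ {\bf polarized of weight $d$}. Thus $X^{2d}$ is Hodge--Riemann exactly when $[\omega]$ polarizes $H^{\ev}(X)$, graded by half the degree.

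Polarizations are Lefschetz, and the primitive spaces of Lefschetz operators vary continuously. So being a polarization is an open condition on $L$ and the pairing, and it is preserved along paths of Lefschetz operators. A polarized space is an orthogonal sum of shifted copies of the spaces $H^*(\CP^m)$. Since products of projective spaces are Hodge--Riemann, tensor products of polarized spaces are polarized.

\begin{noTitle}\label{weyl}
{\bf The Weyl operator.}
A polarization $L$ extends to an action of $\sltwo$ with generators $L,h,\Lambda$, where $h=2k-d$ on $A^k$ and $\Lambda$ is self-adjoint. Put $W=e^{-\Lambda}e^Le^{-\Lambda}$. For $p\in P^k$ and $m=d-2k$,
$$W\frac{L^jp}{j!}=(-1)^j\frac{L^{m-j}p}{(m-j)!}.$$
It follows that the spaces $A^i$ are mutually orthogonal for the form $\langle a,Wb\rangle$, and that this form is definite of sign $(-1)^i$ on $A^i$.
\end{noTitle}

\begin{Lemma}\label{le:alg}
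Let $A$ and $B$ be polarized of weights $d$ and $d-1$. Let $\rho\colon A\to B$ preserve degrees and commute with $L$. If $K=\ker\rho$ contains $K^\perp$, then $K/K^\perp$ is polarized of weight $d$.
\end{Lemma}

\begin{proof}
We may assume $\rho\ne0$. In the $\sltwo$-module $\Hom(A,B)$ we have $[L,\rho]=0$ and $[h,\rho]=\rho$. So $\rho$ generates a two-dimensional submodule, spanned by $\rho$ and $W^{-1}\rho W$. The common kernel of these two maps,
$$\mathcal H=K\cap W^{-1}K,$$
is therefore an $\sltwo$-submodule of $A$. It has its own Lefschetz decomposition, so it is polarized.

By \S\ref{weyl}, the graded subspace $K^\perp$ is complementary to its orthogonal for the form $\langle a,Wb\rangle$. That orthogonal is $W^{-1}K$. Hence $A=K^\perp\oplus W^{-1}K$ and $K=K^\perp\oplus\mathcal H$. The resulting isomorphism $\mathcal H\to K/K^\perp$ respects $L$ and the pairing.
\end{proof}

\section{Cuts, bundles and blowups}\label{se:ops}

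We show that three operations preserve the Hodge--Riemann relations.

\begin{Lemma}\label{le:glue}
If both pieces and the divisor of a cut of $X$ are Hodge--Riemann, then so is $X$.
\end{Lemma}

\begin{proof}
We use the notation of \S\ref{cuts}. Put $A=H^{\ev}(X_1)\oplus H^{\ev}(X_2)$ and $B=H^{\ev}(D)$, and let $\rho(a_1,a_2)=a_1|_D-a_2|_D$. The space $K^\perp$ is the image of the adjoint map $b\mapsto(i_{1*}b,-i_{2*}b)$, where $i_j\colon D\to X_j$ is the inclusion. It lies in $K=\ker\rho$ because the normal Euler classes are opposite. By Lemma~\ref{le:alg}, it suffices to identify $H^{\ev}(X)$ with $K/K^\perp$.

Fix an equivariant collar of $S$. It gives tubular neighborhoods of $D$ in $X_1$ and $X_2$. Let $\mathcal Z$ be the space of closed even forms on $X$ that, near $S$, are pulled back from $D$. Each $a\in\mathcal Z$ defines closed forms $a_j$ on $X_j$ with the same restriction to $D$. We get two maps,
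$$\mathcal Z\to K/K^\perp\qquad\text{and}\qquad\mathcal Z\to H^{\ev}(X).$$
The first is onto, because any class on $X_j$ has a representative that near $D$ is the pullback of a prescribed representative of its restriction.

For the second, note that $D$ is the maximum of $\psi$ on $X_2$. By \S\ref{morse}, every $b\in H^*(D)$ extends to $X_2$. Its pullback under $\pi\colon S\to D$ therefore extends over $\{\psi\le\delta\}$. For any $a\in H^*(X)$, Stokes' theorem now gives $\int_Sa\cdot\pi^*b=0$. By Poincar\'e duality on $D$, the fiber integral of $a|_S$ vanishes. The Gysin sequence shows that $a|_S\in\pi^*H^*(D)$. So every even class has a representative in $\mathcal Z$, and the second map is onto.

The complement of $S$ in $X$ is symplectomorphic to $(X_1\smallsetminus D)\sqcup(X_2\smallsetminus D)$. So for $a,b\in\mathcal Z$,
$$\int_Xab\,\omega^l=\int_{X_1}a_1b_1\,\omega_1^l+\int_{X_2}a_2b_2\,\omega_2^l .$$
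Both targets carry nondegenerate pairings. The case $l=0$ thus shows that the two maps have the same kernel and induce an isometry. The case $l=1$ shows that this isometry commutes with $L$.
\end{proof}

\begin{Lemma}\label{le:bundle}
Let $(F,\omega_F)$ be a closed Hodge--Riemann orbifold, and let $Q\to F$ be a principal orbibundle with compact connected group $G$. Let $Y^{2m}$ be a closed toric symplectic orbifold with a Hamiltonian $G$-action. Let $\tau$ be the coupling class on $E=Q\times_GY$. Then $\sigma+\delta\tau$ polarizes $H^{\ev}(E)$ for all $(\sigma,\delta)\in H^2(F)\times\R_{>0}$ sufficiently close to $([\omega_F],0)$.
\end{Lemma}

\begin{proof}
Since $Y$ has no odd cohomology, there are classes $y_i\in H^{2k_i}(E)$ that restrict to a basis of $H^*(Y)$. Identify $H^{\ev}(F)\otimes H^*(Y)$ with $H^{\ev}(E)$ by $a\otimes y_i|_Y\mapsto\delta^{k_i}ay_i$, and multiply the pairing by $\delta^{-m}$. The pairing of $a\otimes y_i$ with $b\otimes y_j$ becomes
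$$\delta^{k_i+k_j-m}\int_Fab\,\pi_*(y_iy_j),$$
where $\pi_*$ is the fiber integral. This vanishes if $k_i+k_j<m$, and tends to zero with $\delta$ if $k_i+k_j>m$. So the pairing converges to that of $F\times Y$. Insert a factor $\sigma+\delta\tau$ in the same calculation. It shows that this operator converges to $[\omega_F]+[\omega_Y]$. The limit is polarized, and the condition is open.
\end{proof}

The last lemma is needed only for Theorem~\ref{thm:circle}(B). It is familiar in other settings \cite{It,AHK}.

\begin{Lemma}\label{le:blowup}
Let $Z$ be a closed symplectic suborbifold of $(X,\omega)$, and suppose that both are Hodge--Riemann. Let $\widetilde X$ be a weighted blowup along $Z$, with exceptional divisor $E$. Then $\sigma-\eta[E]$ polarizes $H^{\ev}(\widetilde X)$ for all $(\sigma,\eta)\in H^2(X)\times\R_{>0}$ sufficiently close to $([\omega],0)$. The components of $E$ may be given any fixed positive multiplicities.
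\end{Lemma}

\begin{proof}
Different components of $Z$ contribute orthogonal summands, so assume $Z$ is connected, of codimension $2m$. Put $y=-[E]|_E$. The integral $\kappa$ of $y^{m-1}$ over a fiber of $E\to Z$ is positive. The space $H^{\ev}(\widetilde X)$ is the orthogonal sum of $H^{\ev}(X)$ and the span of the classes
$$z_{(j)}=\eta^{j-m/2}\,i_*(zy^{j-1}),\qquad z\in H^{\ev}(Z),\quad 1\le j\le m-1,$$
where $i\colon E\to\widetilde X$ is the inclusion. With $L=\sigma-\eta[E]$ we have
$$\langle z_{(j)},z'_{(l)}\rangle=-\eta^{j+l-m}\!\int_Ezz'y^{j+l-1},\qquad
\langle Lz_{(j)},z'_{(l)}\rangle=-\eta^{j+l-m}\!\int_Ezz'y^{j+l-1}(\sigma+\eta y).$$
Moreover $\langle La,z_{(j)}\rangle=O(\eta^{m/2})$ for $a\in H^{\ev}(X)$. In the limit we obtain the orthogonal sum of $H^{\ev}(X)$ and $H^{\ev}(Z\times\CP^{m-2})$. The second summand is shifted up by one degree, its pairing is multiplied by $-\kappa$, and it is absent if $m=1$. This limit is polarized.
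\end{proof}

\section{Assembling along a circle action}\label{se:assemble}

In this section $X$ is a closed connected symplectic orbifold with a nontrivial Hamiltonian circle action.

\begin{Lemma}\label{le:slab}
\
\begin{enumerate}
\item If $[s,t]$ consists of regular values and $X_r$ is Hodge--Riemann for all $r\in[s,t]$, then $X_{[s,t]}$ is Hodge--Riemann.
\item Suppose that all regular reduced spaces of $X$ are Hodge--Riemann. Suppose also that each critical value lies in arbitrarily short intervals whose slabs are Hodge--Riemann. Then $X$ is Hodge--Riemann.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $r'<r''$ near a regular value $r$, the slab $X_{[r',r'']}$ is $\Phi^{-1}(r)\times_{S^1}S^2$. Its symplectic class is $[\omega_{r'}]+(r''-r')\tau$, where $\tau$ is the coupling class of a sphere with momentum image $[0,1]$. By Lemma~\ref{le:bundle}, all slabs sufficiently near $r$ are Hodge--Riemann. By compactness we can divide $[s,t]$ into finitely many such intervals, and Lemma~\ref{le:glue} gives (1).

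For (2), choose disjoint intervals around the critical values as in the hypothesis. Apply (1) to the gaps between them, and glue by Lemma~\ref{le:glue}.
\end{proof}

\begin{Proposition}\label{prop:assemble}
Suppose that the following orbifolds are Hodge--Riemann:
\begin{enumerate}
\item the fixed components of $X$;
\item the regular reduced spaces of $X$; and
\item for each interior critical value $c$ and all small $\delta>0$, the regular reduced spaces of the blowup $X^{c,\delta}$ of size $\delta$ along the fixed components at level $c$.
\end{enumerate}
Then $X$ is Hodge--Riemann.
\end{Proposition}

\begin{proof}
Let $c$ be a critical value and put $I=[c-\delta/2,c+\delta/2]$. By Lemma~\ref{le:slab}(2), it suffices to show that $X_I$ is Hodge--Riemann for small $\delta$.

Suppose first that $c$ is extremal, with fixed component $F$. In the model of \S\ref{model}, rescale $V$ by $\sqrt\delta$. This identifies $X_I$ with a weighted projective bundle over $F$ that does not depend on $\delta$. Its symplectic class is $[\omega_F]+\delta\tau$, so Lemma~\ref{le:bundle} applies.

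Now let $c$ be interior. Cut $X_I$ along $\psi_F=\delta$ for each fixed component $F$ at level $c$. The outer piece is $(X^{c,\delta})_I$. The new fixed points of the blowup lie at $c\pm\delta$, so $I$ consists of regular values for it. By (3) and Lemma~\ref{le:slab}(1), the outer piece is Hodge--Riemann.

After the same rescaling, the inner piece at $F$ and its divisor are $Q\times_GY$ and $Q\times_GY'$. Here $Y$ is the toric orbifold obtained by cutting $V$ down to
$$\psi_++\psi_-\le1,\qquad|\psi_+-\psi_-|\le\tfrac12,$$
and $Y'\subset Y$ is the divisor where $\psi_++\psi_-=1$. These do not depend on $\delta$, and the symplectic classes again have the form $[\omega_F]+\delta\tau$. By Lemma~\ref{le:bundle}, both bundles are Hodge--Riemann for small $\delta$. Lemma~\ref{le:glue} completes the proof.
\end{proof}

\section{Spaces of complexity one and two: Proof of Theorem~\ref{thm:main}}\label{se:main}

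We begin with an orbifold version of an observation of Lin \cite{Lin}. It rests on the wall-crossing formula for the signature \cite{Me}.

\begin{Lemma}\label{le:bplus}
\
\begin{enumerate}
\item Let $P$ be a four-dimensional weighted projective bundle over a closed connected symplectic orbifold $F$. If $\dim F=4$, assume $b^+(F)=1$. Then $b^+(P)=1$.
\item Let $N$ be a closed connected six-dimensional Hamiltonian $S^1$-orbifold whose four-dimensional fixed components have $b^+=1$. Then every nonempty regular reduced space $N_t$ has $b^+=1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $F$ is a point, then $P$ is a weighted projective plane. If $F$ is a surface, then $b_2(P)=2$ and the fiber class has square zero. If $\dim F=4$, then $P$ and $F$ have the same underlying space. This proves (1).

For a fixed component $F$ of $N$, let $p_F$ and $q_F$ be the numbers of negative and positive weights. On the cut of $N$ below $t$, both $\Phi$ and $-\Phi$ are perfect. Comparing the two resulting expressions for its Poincar\'e polynomial gives
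$$P^{N_t}(x)=\sum_{\Phi(F)<t}P^F(x)\,\frac{x^{2p_F}-x^{2q_F}}{1-x^2}.$$
Next, remove small tubes around the fixed components from $\{\Phi\le t\}$ and divide by the circle. We obtain an oriented orbifold cobordism between $N_t$ and the quotients of the normal sphere bundles. Conjugating the $p_F$ negative coordinates identifies the quotient at $F$ with a weighted projective bundle $P_F$, and changes its orientation by $(-1)^{p_F}$. Hence
$$\sign(N_t)=\sum_{\Phi(F)<t}(-1)^{p_F}\sign(P_F).$$
An interior component has $(p_F,q_F)=(1,2)$, $(2,1)$ or $(1,1)$. Its contribution to the pair $(b_2,\sign)$ is respectively $(1,-1)$, $(-1,1)$ or $(0,0)$. So only the minimum contributes to $b^+=\frac12(b_2+\sign)$. It contributes $b^+(P_F)$, which is $1$ by (1).
\end{proof}

\subsection*{Proof of Part (A) of Theorem~\ref{thm:main}}
Let $\cC$ be the class of closed connected Hamiltonian torus orbifolds $X^{2d}$ such that
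\begin{itemize}
\item the generic orbit has dimension at least $d-2$, and
\item every four-dimensional fixed component has $b^+=1$.
\end{itemize}
Replacing $T$ by a subtorus, we may assume that it acts with finite kernel. A subtorus $K$ then acts with finite kernel on the normal spaces of $X^K$. So components of $X^T$ have dimension at most four. If $K$ has codimension one, components of $X^K$ have dimension at most six.

The class $\cC$ is closed under small blowups along fixed components. This follows from \S\ref{model} and Lemma~\ref{le:bplus}(1).

It also contains the components of any regular reduced space $X_t$ of $X\in\cC$ by a circle in $T$. Indeed, the points with infinite stabilizer have codimension at least two, so the generic orbit in $X_t$ has dimension $\dim T-1$. A fixed point of $X_t$ is a one-dimensional $T$-orbit in $X$. Therefore each fixed component of $X_t$ is a component of some $N_t$, where $N$ is a component of $X^K$ and $K$ is a codimension one subtorus that generates $T$ together with the circle. The fixed components of the circle on $N$ are components of $X^T$. If $\dim N_t=4$, then Lemma~\ref{le:bplus}(2) gives $b^+(N_t)=1$, as required.

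We now prove by induction on the dimension that every $X\in\cC$ is Hodge--Riemann. If $T$ acts trivially, then either $\dim X\le2$, or $\dim X=4$ and $b^+(X)=1$. In both cases \eqref{eq:HR} holds. Otherwise choose a circle in $T$ whose fixed set is $X^T$. By the two closure properties, the components of all the orbifolds listed in Proposition~\ref{prop:assemble} belong to $\cC$. They have smaller dimension than $X$, so they are Hodge--Riemann. Hence so is $X$.

Finally, let $\xi$ be a regular value for a subtorus $S\subset T$. Then $\xi$ restricts to a regular value for a generic circle in $S$. Reduction in stages shows that the components of the reduced space at $\xi$ belong to $\cC$. \hfill\qed

\subsection*{Proof of Part (B) of Theorem~\ref{thm:main}}
By \S\ref{morse}, $M$ has no odd cohomology, so Part (A) gives the hard Lefschetz property. In particular, $[\omega]\colon H^{2k-2}(M)\to H^{2k}(M)$ is injective for $2k\le n$. Together with Poincar\'e duality, this gives unimodality. \hfill\qed

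\subsection*{Proof of Part (C) of Theorem~\ref{thm:main}}
The fixed components are points and surfaces, so Part (A) covers the even degrees. For the odd degrees we compare restrictions along the one-skeleton, as in \cite{HK}. We may assume that some fixed surface has genus $g>0$, since otherwise $H^{\odd}(M)=0$.

The $n-1$ normal weights of a fixed surface form a basis of the weight lattice. So the surface is the preimage of a smooth vertex of the polytope $\Delta=\Phi(M)$. Conversely, the preimage $F_v$ of any vertex $v$ is the minimum of a generic component of $\Phi$. By \S\ref{morse}, restriction $H^1(M)\to H^1(F_v)$ is an isomorphism. Thus every $F_v$ is a surface of genus $g$, and $\Delta$ is the polytope of a toric manifold $M_\Delta$ of dimension $2n-2$. Restriction to the fixed set gives an embedding
\begin{equation}\label{eq:odd}
H_T^{\odd}(M)\hookrightarrow H^1(M)\otimes\bigoplus_vR .
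\end{equation}

Let $N$ be the preimage of an edge with ends $v$ and $v'$. It is a connected submanifold fixed by a subtorus $K$ of codimension one, and $H^1(N)\cong H^1(F_v)\cong H^1(M)$ as before. We have $H_K^{\odd}(N)=H^{\odd}(N)\otimes H^*(BK)$, and only $H^1(N)$ survives restriction to a surface. So the components of a class in \eqref{eq:odd} at $v$ and $v'$ have the same image in $H^1(M)\otimes H^*(BK)$.

These congruences are exactly the ones that define $H_T^*(M_\Delta)$ inside $\bigoplus_vR$ \cite{TW}. So the image of \eqref{eq:odd} lies in $H^1(M)\otimes H_T^*(M_\Delta)$. The Morse index of $F_v$ in $M$ equals that of the corresponding fixed point in $M_\Delta$. The two modules therefore have the same Poincar\'e series, and they are equal.

On both modules, the equivariant symplectic class acts at $v$ as multiplication by the linear form $v$. This is because $[\omega]$ annihilates $H^1(F_v)$. Dividing by $R^{>0}$, we obtain
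$$H^{2k+1}(M)\cong H^1(M)\otimes H^{2k}(M_\Delta),$$
with $[\omega]$ acting as the symplectic class of $M_\Delta$. Hard Lefschetz for $M_\Delta$ shows that $[\omega]^{n-2k-1}$ maps $H^{2k+1}(M)$ isomorphically onto $H^{2n-2k-1}(M)$. \hfill\qed

\section{Isolated fixed points in any complexity: Proof of Theorem~\ref{thm:circle}}\label{se:circle}

\subsection*{Proof of Part (A) of Theorem~\ref{thm:circle}}
Let $2\lambda_p$ be the index of the fixed point $p$. Put $\beta_j=b_{2j}(M)$, which is the number of points with $\lambda_p=j$. Choose the generator $u$ of $H^2(BS^1)$ so that the equivariant symplectic class restricts to $\Phi(p)u$ at $p$. The equivariant Euler class at $p$ is then $e_pu^n$, where $e_p$ has sign $(-1)^{n-\lambda_p}$.

Let $V$ be the space of real functions on the fixed set. Restricting and setting $u=1$ embeds $H^{2k}_{S^1}(M)$ as a subspace $V_k\subset V$. By \S\ref{morse}, $V_k/V_{k-1}=H^{2k}(M)$. By the localization formula of Atiyah--Bott and Berline--Vergne \cite{AB,BV}, the functional $f\mapsto\sum_pf(p)/e_p$ vanishes on $V_{n-1}$ and induces $\int_M$ on $V_n/V_{n-1}$.

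We prove \eqref{eq:HR} by induction on $k$. Choose a number $c_j$ that strictly separates the values of $\Phi$ at the points with $\lambda_p\le j$ from those at the points with $\lambda_p>j$. Define a nondegenerate form on $V$ by
$$B(f,g)=(-1)^k\sum_p\frac{f(p)g(p)}{e_p}\prod_{j=k}^{n-k-1}\big(\Phi(p)-c_j\big).$$
The term at $p$ is positive if $k\le\lambda_p\le n-k$. It has sign $(-1)^{k-\lambda_p}$ if $\lambda_p<k$, and sign $(-1)^{k-(n-\lambda_p)}$ if $\lambda_p>n-k$. Since $\beta_j=\beta_{n-j}$, the negative index of $B$ is $2(\beta_{k-1}+\beta_{k-3}+\cdots)$.

By localization, $B(V_{k-1},V_k)=0$, and $B$ induces the form $(-1)^k\int_M\alpha\alpha'\omega^{n-2k}$ on $H^{2k}(M)$. So $H^{2k}(M)$ embeds isometrically in the nondegenerate space $U=V_{k-1}^\perp/V_{k-1}$. The negative index of $U$ is
$$\nu=2(\beta_{k-1}+\beta_{k-3}+\cdots)-\dim V_{k-1}=\beta_{k-1}-\beta_{k-2}+\beta_{k-3}-\cdots.$$

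By the inductive hypothesis, $[\omega]H^{2k-2}(M)$ is the orthogonal sum of the spaces $[\omega]^{k-j}P^j$ with $j<k$. The $j$th space has dimension $\beta_j-\beta_{j-1}$, and $B$ is definite on it of sign $(-1)^{k-j}$. Thus $[\omega]H^{2k-2}(M)$ is a nondegenerate subspace of $U$ that already has negative index $\nu$. Its orthogonal complement in $U$ is therefore positive definite. That complement contains $P^k$, which proves \eqref{eq:HR}. \hfill\qed

\subsection*{Proof of Part (B) of Theorem~\ref{thm:circle}}
Let $\omega_s$, $0\le s\le1$, be a smooth path of invariant symplectic forms, with $\omega_0$ K\"ahler. By cutting off the higher order terms of invariant local potentials, we may extend the path so that $\omega_0$ is flat near the fixed points. Since $b_1(M)=0$, there is a smooth family of momentum maps $\Phi_s$. At each fixed point $p$, choose a smooth family of equivariant Darboux charts, holomorphic for $s=0$, and define $\psi_p$ as in \S\ref{model}. Fix $\delta_0>0$ so that the sets $\{\psi_p\le2\delta_0\}$ lie in the charts and are disjoint.

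Let $\delta=(\delta_p)$ with $0\le\delta_p\le\delta_0$. Let $M(s,\delta)$ be the blowup of $(M,\omega_s)$ of size $\delta_p$ at each $p$, where size zero means no blowup. Its reduced space $M(s,\delta)_t$ is regular when $\delta_p\ne|t-\Phi_s(p)|$ for all $p$, and we use the notation only in that case. This space is unaffected by the blowup at $p$ if $\delta_p<|t-\Phi_s(p)|$. We claim that
\begin{equation}\label{eq:mono}
\text{if $M(s,\delta)_t$ is Hodge--Riemann and $\delta'\le\delta$, then so is $M(s,\delta')_t$.}
\end{equation}
Indeed, $M(s,\delta)_t$ is obtained from $M(s,\delta')_t$ by cuts along hypersurfaces $\psi_p=\delta_p$. The inner pieces and the divisors are toric or empty, so Lemma~\ref{le:glue} applies.

Call $(s,t)$ {\bf good} if $M(s,\delta)_t$ is Hodge--Riemann for some $\delta$. This is an open condition, and it holds when $t\notin\Phi_s(M)$.

Suppose that $(s,t)$ is good for every $t$. By \eqref{eq:mono}, the regular reduced spaces of $(M,\omega_s)$ are Hodge--Riemann. At a critical value, choose $\delta$ as in the definition. Thin slabs of $M(s,\delta)$ there are Hodge--Riemann, by openness and Lemma~\ref{le:slab}(1). Gluing back the toric pieces gives the same for thin slabs of $M$. By Lemma~\ref{le:slab}(2), $(M,\omega_s)$ is Hodge--Riemann. It therefore suffices to show that every pair is good.

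Suppose not. The pairs that are not good form a compact set. Let $(s_0,c)$ be its first element in the lexicographic order, and put $J=\{p\mid\Phi_{s_0}(p)=c\}$. We restrict attention to $s$ near $s_0$ and $|t-c|\le\varepsilon$. We arrange that on this range $|t-\Phi_s(p)|<\delta_0/2$ for $p\in J$, and $t\ne\Phi_s(p)$ for $p\notin J$. Consider the $\delta$ with
\begin{equation}\label{eq:region}
\delta_p>|t-\Phi_s(p)|\ \text{ for }p\in J,\qquad\delta_p=0\ \text{ for }p\notin J .
\end{equation}
The orbifolds $M(s,\delta)_t$ form a smooth family over this contractible region. So their even cohomology is a single ring $A$. The symplectic class $\ell(s,t,\delta)\in A^1$ is affine in $(t,\delta)$, with coefficients continuous in $s$ \cite{DH}. For small $\eta\ge0$, let $m(s,t,\eta)$ be the value of this affine function at $\delta_p=|t-\Phi_s(p)|+\eta$, $p\in J$.

We claim that if $(s,t)$ is good, then $m(s',t',\eta)$ is a polarization for all $(s',t',\eta)$ near $(s,t,0)$ with $\eta>0$. Put $J'=\{p\mid\Phi_s(p)=t\}\subset J$. By \eqref{eq:mono}, there is a Hodge--Riemann space $M(s,\delta)_t$ with $\delta_p>0$ exactly for $p\in J'$. For $p\in J\smallsetminus J'$, raise $\delta_p$ to $|t'-\Phi_{s'}(p)|+\eta$. This cuts $M(s',\delta)_{t'}$ along $\min(\psi_+,\psi_-)=\eta/2$. It is a weighted blowup, of size proportional to $\eta$, along a weighted projective space. (The point $p$ is interior, because extremal values are good.) By Lemma~\ref{le:blowup}, the result is Hodge--Riemann. Lowering $\delta_p$ for $p\in J'$ by \eqref{eq:mono} proves the claim.

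Thus each good pair determines a connected component of the set of polarizations of $A$, and this component is locally constant. The pairs that precede $(s_0,c)$ are good and form a connected set. So they all determine the same component $C$. In particular, $m(s_0,c-\varepsilon,\eta)\in C$ for small $\eta>0$.

Suppose that $s_0>0$. For $s<s_0$ we have $m(s,c+\varepsilon,0)\in\overline C$, and hence also $m(s_0,c+\varepsilon,0)\in\overline C$. By Proposition~\ref{prop:convex}, the open set $C$ is convex. So it contains the midpoint of $m(s_0,c-\varepsilon,\eta)$ and $m(s_0,c+\varepsilon,0)$. That midpoint is $\ell(s_0,c,\delta)$ with $\delta_p=\varepsilon+\eta/2$ for $p\in J$. Hence $(s_0,c)$ is good, a contradiction.

Suppose that $s_0=0$. Each $M(0,\delta)$ has an invariant K\"ahler structure. To construct it, add to the toric symplectic potential of each flat chart a convex function of $\psi_p$. Choose this function to be affine for $\psi_p\ge\frac32\delta_0$ and to have the singularity $\frac12(\psi_p-\delta_p)\log(\psi_p-\delta_p)$ prescribed in \cite{Gu}. The reduced spaces are then K\"ahler orbifolds, so every class $\ell(0,t,\delta)$ in the connected region \eqref{eq:region} is Lefschetz \cite{WZ}. One of these classes is a polarization, so all of them are. Again $(s_0,c)$ is good, a contradiction. \hfill\qed

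\appendix

\section{Convexity of the set of polarizations}

Let $A$ and its pairing be as in Section~\ref{se:alg}. Let $\mathfrak a$ be a vector space of commuting self-adjoint operators of degree one. The calculation below is an elementary form of Griffiths' curvature formula for Hodge bundles \cite{Gr}. For cubic forms, related convex cones occur in Wilson's work on Calabi--Yau threefolds \cite{Wi}.

\begin{Proposition}\label{prop:convex}
Each connected component $C$ of the set of polarizations in $\mathfrak a$ is convex.
\end{Proposition}

\begin{proof}
For $L\in\mathfrak a$ put $(a,b)_L=\langle a,e^Lb\rangle$. Let $D_k(L)$ be the determinant of this form on $A^{\le k}$, in a fixed basis. It is a polynomial in $L$. If $a\in A^k$ and $L^{d-2k}a=0$, then $(a,A^{\le k})_L=0$. So $D=\prod_kD_k$ vanishes at every operator that is not Lefschetz. A Lefschetz operator in $\overline C$ lies in $C$, so $D$ vanishes on the boundary of $C$.

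Let $L\in C$. By \S\ref{weyl}, $(a,b)_L=\langle e^\Lambda a,We^\Lambda b\rangle$. Hence the spaces $U_k=e^{-\Lambda}A^k$ are mutually orthogonal for $(\,,)_L$, and this form is definite of sign $(-1)^k$ on $U_k$. Moreover $A^{\le k}=U_0\oplus\dots\oplus U_k$. In particular $D(L)\ne0$.

Any $E\in\mathfrak a$ is self-adjoint for $(\,,)_L$. Let $\Pi$ be the orthogonal projection onto $A^{\le k}$. Then $D_k(L+tE)/D_k(L)$ is the determinant of $\Pi e^{tE}$ on $A^{\le k}$. The operator $(1-\Pi)E$ kills $A^{\le k-1}$ and maps $U_k$ to $U_{k+1}$. So, for an orthogonal basis $\{v_i\}$ of $U_k$,
$$\frac{d^2}{dt^2}\Big|_{t=0}\log|D_k(L+tE)|=\tr\big(\Pi E(1-\Pi)E\Pi\big)=\sum_i\frac{\big((1-\Pi)Ev_i,(1-\Pi)Ev_i\big)_L}{(v_i,v_i)_L}\le0 .$$
Thus $\log|D|$ is concave on every segment in $C$. On such a segment, $|D|$ is at least the smaller of its values at the ends.

Consider the pairs in $C\times C$ that are joined by a segment in $C$. They form a nonempty open set. For a limit of such pairs in $C\times C$, the segment lies in $\overline C$, and the lower bound shows that $D$ does not vanish on it. So it lies in $C$. The set is therefore closed as well, and it equals $C\times C$.
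\end{proof}

\end{document}
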